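\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\biggabs}[1]{\bigg\lvert#1\bigg\rvert}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Upper bounds on cubic moments of eigenfunctions\\ on curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study integrals of products of three Laplace eigenfunctions on a surface. The random wave
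conjecture predicts that in negative curvature the third moment of a normalised eigenfunction tends
to zero as its frequency $\lambda$ grows. We prove this for all eigenfunctions of every closed
surface of negative curvature, with the bound $\lambda^{-1/6}(\ln\lambda)^{-1/2}$. The bound
$\lambda^{-1/6}$ holds wherever the curvature does not vanish, for any three frequencies which form
a non-degenerate triangle, and it is sharp for quasimodes. We then turn to the modular surface and
deduce a subconvex estimate for triple product $L$-functions in which all three Maass forms vary.
\end{abstract}

\section{Introduction}

According to the random wave conjecture of Berry \cite{Ber77}, the highly excited eigenfunctions of
a classically chaotic system behave like Gaussian random fields. For hyperbolic surfaces this was
formulated as a statement on the distribution of values, and tested numerically, by Hejhal and Rackner
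\cite{HejRac92}.

Take for instance a closed surface $M$ of negative curvature and unit area, and real eigenfunctions
$\psi$ with $-\Delta\psi=\lambda^2\psi$ and $\norm{\psi}=1$, where $\norm{\cdot}$ is the $L^2$-norm.
In terms of moments the conjecture states that
\begin{equation}\label{eq:moments}
\lim_{\lambda\to\infty}\int_M\chi\,\psi^k\,\ud x=c_k\int_M\chi\,\ud x
\end{equation}
for every $\chi\in C^\infty(M)$, where $c_k$ is the $k$-th moment of a standard Gaussian variable.
The case $k=1$ is elementary. The case $k=2$ holds for almost all eigenfunctions by the quantum
ergodicity theorem, with a logarithmic rate due to Zelditch \cite{Zel94} and Schubert \cite{Sch05}.
For $k=3$ the limit should be zero. This has been proved for Hecke--Maass forms on the modular
surface, by Watson \cite{Wat02} for $\chi=1$, and by Huang \cite{Hua24} for compactly supported
$\chi$ with the bound $O(\lambda^{-1/12+\varepsilon})$. Both proofs go through $L$-functions. On a
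general surface of negative curvature the case $k=3$ has, to our knowledge, been open even for almost
all eigenfunctions. The purpose of this paper is to settle it.

It costs nothing to allow three different eigenfunctions. Throughout, $M$ is a smooth closed
Riemannian surface and $K$ is its Gauss curvature. For $\delta>0$ we call three frequencies
$\delta$-admissible if
\begin{equation}\label{eq:admissible}
\lambda_i+\lambda_j-\lambda_k\geq\delta(\lambda_1+\lambda_2+\lambda_3)
\qquad\text{whenever}\quad\{i,j,k\}=\{1,2,3\}\,\, .
\end{equation}
They are then the sides of a non-degenerate triangle, and in particular of comparable size. We write
$\lambda:=\lambda_3$ and assume $\lambda\geq2$. Three equal frequencies are $1/3$-admissible.

\begin{thm}\label{thm:negative}
Assume that $K<0$ on $M$, and let $\chi\in C^\infty(M)$ and $\delta>0$. There is a $C>0$ such that
\begin{equation}\label{eq:negative}
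\biggabs{\int_M\chi\,u_1u_2u_3\,\ud x}\leq C\lambda^{-1/6}(\ln\lambda)^{-1/2}
\end{equation}
for all normalised eigenfunctions $u_1,u_2,u_3$ with $\delta$-admissible frequencies. In particular
\eqref{eq:moments} holds for $k=3$ along every sequence of eigenfunctions.
\end{thm}

No exceptional set of eigenfunctions has to be removed. Some hypothesis on the curvature is needed,
however. On the hexagonal flat torus there are dual lattice vectors $k_1,k_2,k_3$ of equal length with
sum zero, and the cube of the eigenfunction $\sum_j\cos(n\la k_j,x\ra)$ has mean value $3/2$ for
every $n\geq1$. Our second result shows that the power of $\lambda$ in \eqref{eq:negative} is a local
effect of curvature of either sign. For $u\in H^2(M)$ set
\begin{equation}
\norm{u}_\lambda:=\norm{u}+\lambda^{-1}\norm{(\Delta+\lambda^2)u}\,\, .
\end{equation}

\begin{thm}\label{thm:local}
Let $\chi\in C^\infty(M)$, assume that $K$ has no zero on $\supp\chi$, and let $\delta>0$. There is a
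$C>0$ such that for all $\delta$-admissible frequencies and all $u_j\in H^2(M)$
\begin{equation}\label{eq:local}
\biggabs{\int_M\chi\,u_1u_2u_3\,\ud x}\leq C\lambda^{-1/6}\prod_{j=1}^3\norm{u_j}_{\lambda_j}\,\, .
\end{equation}
If $\chi\neq0$ this is sharp: for all sufficiently large $\delta$-admissible frequencies there are
$u_j\neq0$ for which the reverse inequality holds with a constant $c>0$ independent of the
frequencies.
\end{thm}

Jakobson and Nadirashvili \cite{JakNad02} showed that the positive and negative parts $\psi^\pm$ of a
real eigenfunction have comparable $L^p$-norms. Since the $L^3$-norm of a normalised eigenfunction is
bounded below, Theorem \ref{thm:local} gives the asymptotic symmetry
\begin{equation}
\norm{\psi^+}_{L^3}/\norm{\psi^-}_{L^3}=1+O(\lambda^{-1/6})
\end{equation}
on every closed surface whose curvature has no zero. On the modular surface the theorem replaces
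Huang's exponent $1/12$ by $1/6$, without using Hecke operators, and it breaks the convexity bound
for triple product $L$-functions, see Theorem \ref{thm:L}. We do not expect \eqref{eq:negative} to be
optimal for true eigenfunctions. For Hecke--Maass forms and $\chi=1$ the Lindel\"of hypothesis would
give $\lambda^{-1+\varepsilon}$. We have nothing to say about \eqref{eq:moments} for $k\geq4$.

The plan of the proof is taken from Schubert's bound on the rate of quantum ergodicity \cite{Sch05}.
One dominates a matrix element by a sum of squared transition amplitudes, with a non-negative weight
whose Fourier transform is supported in $[-T,T]$. This sum is a time average of an autocorrelation
function. If the errors grow at most exponentially in time, one can take $T$ proportional to
$\ln\lambda$ and gain a factor $1/T$. In \cite{Sch05} the observable is a fixed pseudo-differential
operator, and the autocorrelation function is evaluated with Egorov's theorem. Here the observable is
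multiplication by $\chi u_1$, which oscillates on the scale of the wavelength, and Egorov's theorem is
not available. Its place is taken by Proposition \ref{prop:correlation}, which shows that times of
size $\tau$ contribute $O((\lambda\tau)^{-1/2})$. The reason is that a certain determinant can be
computed exactly in terms of Jacobi fields. It vanishes identically on a flat surface, and never in
negative curvature.

Other ingredients have precedents as well. The representation of eigenfunctions by oscillatory
integrals and the transversal bilinear estimate are used as in \cite{BurGerTzv05}. On hyperbolic
surfaces, positivity and the regrouping of the four factors in $\abs{u_1u_2}^2$ underlie the work of
Bernstein and Reznikov \cite{BerRez10,Rez08}, who treat triple products with two factors fixed. Christ
\cite{Chr20} obtained small power gains, in terms of $L^\infty$-norms, for trilinear oscillatory
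integrals under a non-degeneracy condition on the phase. Triple products have been studied on average
over the eigenfunctions in \cite{Wym22,WymXiZha26}.

Section \ref{sec:prel} contains the tools we need and a reduction to a model integral. Theorems
\ref{thm:negative} and \ref{thm:local} are proved in Section \ref{sec:proofs}, and Section
\ref{sec:maass} is about Maass forms.

\section{Preliminaries}\label{sec:prel}

We rely on two known results, the Hadamard parametrix up to logarithmic times and H\"ormander's
$L^2$-estimate for oscillatory integrals. In both we have to keep track of the constants.

Let $P=\sqrt{-\Delta}$, and let $\psi_n$ be an orthonormal basis with $P\psi_n=\mu_n\psi_n$. We denote
by $\cE_\lambda$ the span of the $\psi_n$ with $\abs{\mu_n-\lambda}\leq1$, and by $\Pi_\lambda$ the
projector onto it. We fix $r_0\in(0,1/10]$ smaller than a tenth of the injectivity radius. The
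constants $c,C>0$ may change from line to line and do not depend on the frequencies. We may assume that
$\lambda$ is large, since both theorems are trivial otherwise.

\begin{prop}\label{prop:kernel}
Let $\beta$ range over a bounded subset of $C_c^\infty([1,4])$, and let $W_\tau(x,x')$ be the kernel of
$\int\beta(t/\tau)\ue^{\ui t(\lambda-P)}\,\ud t$.

{\rm(i)} For $\lambda^{-1/3}\leq\tau\leq r_0$ we have
\begin{equation}\label{eq:kernel-short}
W_\tau(x,x')=(\lambda/\tau)^{1/2}\,\ue^{\ui\lambda d(x,x')}\,b(x,x')+O(\lambda^{-1})\,\, ,
\end{equation}
where $b$ is supported in $\tau/2\leq d(x,x')\leq4\tau$, and in local coordinates the functions
$(x,w)\mapsto b(x,x+\tau w)$ are bounded in $C^\infty$.

{\rm(ii)} Assume that $K<0$, fix $\tau_1>0$ and let $\tau_1\leq\tau\leq\ln\lambda$. Lift $x,x'$ to a
fixed compact part of the universal cover, whose distance we also call $d$. Then
\begin{equation}\label{eq:kernel-long}
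W_\tau(x,x')=\lambda^{1/2}\sum_g\ue^{\ui\lambda d(x,gx')}\,b_g(x,x')+O(\ue^{C\tau}\lambda^{-1})\,\, ,
\end{equation}
where the sum is over $O(\ue^{C\tau})$ deck transformations and $b_g$ is supported in
$\tau/2\leq d(x,gx')\leq4\tau$. In the region $\tau/4\leq d(x,gx')\leq5\tau$ the derivatives of order
at most $k$ of $b_g$ and of $d(x,gx')$ are $O(\ue^{C_k\tau})$.
\end{prop}

\begin{proof}
We can replace $\ue^{-\ui tP}$ by $2\cos tP$. The difference contributes a function of $P$ whose value
at $\mu_n$ is $O_N(\tau(\tau(\lambda+\mu_n))^{-N})$ for every $N$, and its kernel is
$O(\lambda^{-1})$ because $\lambda\tau\geq\lambda^{2/3}$.

For $0<t\leq5r_0$ the Hadamard parametrix reads
\begin{equation}\label{eq:hadamard}
\cos(tP)(x,x')=\sum_{\nu=0}^N\alpha_\nu(x,x')\,t\,\big(t^2-d(x,x')^2\big)_+^{\nu-3/2}+R(t,x,x')\,\, ,
\end{equation}
with smooth $\alpha_\nu$, and with a remainder which vanishes for $d>t$ and is $C^1$ if $N$ is fixed
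large enough. If $K<0$, then \eqref{eq:hadamard} holds on the universal cover for all $t>0$, the
functions $R$ and $\pa_tR$ are $O(\ue^{Ct})$, and each derivative of $\alpha_\nu$, and of $d$ away from
the diagonal, grows at most exponentially in $d$. The kernel on $M$ is the sum over the deck
transformations, and $O(\ue^{Ct})$ of them contribute. For these facts see \cite{Bera77,Sog14,Kee24}.

One integration by parts in $t$ shows that $R$ only contributes to the error terms. In the $\nu$-th
term put $d=\tau r$, $t=\tau(r+\sigma)$ and $\mu=\lambda\tau$. The $t$-integral becomes
\begin{equation}
\tau^{2\nu-1}\ue^{\ui\mu r}\int\sigma_+^{\nu-3/2}\,\ue^{\ui\mu\sigma}\,
\beta(r+\sigma)\,(r+\sigma)\,(2r+\sigma)^{\nu-3/2}\,\ud\sigma\,\, ,
\end{equation}
where $\sigma_+^{-3/2}$ is understood as a distribution. The integral and all its $r$-derivatives are
$O(\mu^{1/2-\nu})$. It vanishes for $r\geq4$. For $r\leq3/4$ it is $O(\mu^{-\infty})$, because the
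point $\sigma=0$ is then outside the support, so we can cut it off smoothly to $r\geq1/2$. This proves
(ii). It also proves (i), since $\tau^{-1}d(x,x+\tau w)$ is bounded in $C^\infty$ for $\abs{w}$
comparable to $1$.
\end{proof}

For $B\geq2$ we say that a pair $(\Phi,a)$ of functions on $\R^m$ is $B$-bounded if the following
holds. The amplitude $a$ is smooth and supported in a ball of radius $B$, the phase $\Phi$ is real and
smooth on the $1/B$-neighbourhood $U$ of $\supp a$, and the derivatives of $a$ and $\nabla\Phi$ of
order at most $k$ are bounded by $B$. Here $k$ is a sufficiently large number which depends only on
$m$, as do the exponents of $B$ below.

\begin{prop}[\cite{Hor73}]\label{prop:hormander}
If $(\Phi,a)$ is $B$-bounded on $\R^n\times\R^n$ and $\abs{\det\Phi_{XY}}\geq1/B$ on $U$, then for
$\mu\geq1$
\begin{equation}
\biggabs{\iint\ue^{\ui\mu\Phi(X,Y)}a(X,Y)F(X)G(Y)\,\ud X\ud Y}\leq B^C\mu^{-n/2}\norm{F}\norm{G}\,\, .
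\end{equation}
\end{prop}

The polynomial dependence on $B$ comes out of the usual proof. One cuts $a$ into $B^C$ pieces,
supported in products of balls on which
$\abs{\Phi_X(X,Y)-\Phi_X(X,Y')}\geq B^{-C}\abs{Y-Y'}$. For the operator $A$ defined by one piece,
$n+1$ integrations by parts bound the kernel of $A^*A$ by $B^C(1+\mu\abs{Y-Y'})^{-n-1}$, and Schur's
test applies.

We need the standard variant with auxiliary variables. For a phase $\Phi(X,Y,\theta)$ with
$X,Y\in\R^2$ and $\theta\in\R^4$ we introduce the square matrices
\begin{equation}
E_\Phi:=\begin{pmatrix}\Phi_{\theta X}&\Phi_{\theta Y}\end{pmatrix}\,\, ,\qquad
D_\Phi:=\begin{pmatrix}\Phi_{XY}&\Phi_{X\theta}\\ \Phi_{\theta Y}&\Phi_{\theta\theta}\end{pmatrix}\,\, .
\end{equation}

\begin{cor}\label{cor:hormander}
Let $(\Phi,a)$ be $B$-bounded. Assume that $\abs{\det E_\Phi}\geq1/B$ on $U$, and that
$\abs{\det D_\Phi}\geq1/B$ at the points of $U$ where $\Phi_\theta=0$. Then for $\mu\geq1$
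\begin{equation}\label{eq:cor-hormander}
\biggabs{\iiint\ue^{\ui\mu\Phi}\,a\,F(X)G(Y)\,\ud X\ud Y\ud\theta}\leq B^C\mu^{-3}\norm{F}\norm{G}\,\, .
\end{equation}
\end{cor}

\begin{proof}
Apply the inverse function theorem to $(X,Y)\mapsto\Phi_\theta$. If $C_1$ is large enough, it shows
that a point within $1/(2B)$ of $\supp a$ at which $\abs{\Phi_\theta}\leq B^{-C_1}$ is so close to a
zero of $\Phi_\theta$ in $U$ that $\abs{\det D_\Phi}\geq1/(2B)$. Split $a$ smoothly into a part where
$\abs{\Phi_\theta}\geq B^{-C_1}/4$ and a part where $\abs{\Phi_\theta}\leq B^{-C_1}/2$. For the first
part three integrations by parts in $\theta$ give \eqref{eq:cor-hormander}.

For the second part choose $\eta\in C_c^\infty(\R^4)$ with $\int\eta=1$. The integral is equal to
\begin{equation}
\int\ue^{\ui\mu\Phi(X,Y,p+q)}\,a(X,Y,p+q)\,\eta(q)\,F(X)G(Y)\,\ud X\ud p\,\ud Y\ud q\,\, .
\end{equation}
The variables $p,q$ stay in balls of radius $O(B)$, and the mixed Hessian of the phase with respect to
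$(X,p)$ and $(Y,q)$ is $D_\Phi$. So Proposition \ref{prop:hormander} applies with $n=6$ and with $B$
replaced by a power of $B$.
\end{proof}

We now bring the product of two eigenfunctions into a normal form. Set $\kappa_j=\lambda_j/\lambda$.
By a \emph{transversal product} we mean a function
\begin{equation}\label{eq:model}
v(x)=\lambda\int_{\R^2}\ue^{\ui\lambda\Theta(x,y)}a(x,y)f_1(y_1)f_2(y_2)\,\ud y\,\, ,\qquad
\Theta=\kappa_1\varphi_1(x,y_1)+\kappa_2\varphi_2(x,y_2)\,\, ,
\end{equation}
with $\norm{f_1}=\norm{f_2}=1$ and the following properties. There is a set $V$, the product of a
coordinate disc in $M$ and a disc in $\R^2$, both with radius bounded below, on which $a$ and the real
functions $\varphi_j$ are bounded in $C^\infty$. The amplitude is supported in the product of the
concentric discs of half the radii. On $V$ the gradients $e_j:=\nabla_x\varphi_j$ satisfy
\begin{equation}\label{eq:transversal}
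\abs{e_j}=1\,\, ,\qquad\abs{\pa_{y_j}e_j}\geq c\,\, ,\qquad\abs{e_1\wedge e_2}\geq c\,\, ,
\end{equation}
and furthermore
\begin{equation}\label{eq:injective}
\abs{K(x)}\geq c\,\, ,\qquad\abs{\Theta_x(x,y')-\Theta_x(x,y)}\geq c\abs{y'-y}\,\, .
\end{equation}
The columns of $\Theta_{xy}$ correspond to the vectors $\kappa_j\pa_{y_j}e_j$, which are orthogonal to
$e_j$. Hence \eqref{eq:transversal} implies $\abs{\det\Theta_{xy}}\geq c$, and Proposition
\ref{prop:hormander} with $n=2$ gives
\begin{equation}\label{eq:bilinear}
\norm{v}\leq C\,\, .
\end{equation}

\begin{lem}\label{lem:reduction}
Assume that $K$ has no zero on $\supp\chi$ and that the frequencies are $\delta$-admissible. For
normalised $u_1\in\cE_{\lambda_1}$ and $u_2\in\cE_{\lambda_2}$ there are transversal products $v_s$,
with uniform constants, and a positive measure $\nu$ of bounded mass such that
\begin{equation}
\bigg\lVert\Pi_\lambda(\chi u_1u_2)-\int\Pi_\lambda v_s\,\ud\nu(s)\bigg\rVert\leq C\lambda^{-1}\,\, .
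\end{equation}
\end{lem}

\begin{proof}
By a partition of unity we can assume that $\chi$ is supported in a small disc, with centre $x_0$, on
which $\abs{K}\geq c$. Fix a non-zero $\beta\geq0$ in $C_c^\infty([1,4])$. The real part of
$m(s)=\int\beta(t/r_0)\ue^{\ui ts}\,\ud t$ is bounded below on $[-1,1]$, so
$u_j=m(\lambda_j-P)h_j$ with $\norm{h_j}\leq C$. We use \eqref{eq:kernel-short} with $\tau=r_0$ and
introduce polar coordinates $x'=\exp_{x_0}(r(\cos y,\sin y))$. Up to an error $O(\lambda^{-1})$ in the
supremum norm, $u_j$ is on the disc an integral over $r\in[r_0/4,5r_0]$ of functions
\begin{equation}
\lambda^{1/2}\int\ue^{\ui\lambda_j\varphi(x,y)}a_j(x,y)\,h_j(r,y)\,\ud y\,\, ,\qquad
\varphi(x,y)=d\big(x,\exp_{x_0}(r(\cos y,\sin y))\big)\,\, .
\end{equation}
Here $a_j$ and $\varphi$ are bounded in $C^\infty$, and $\int\norm{h_j(r,\cdot)}\,\ud r\leq C$. The
gradient $\nabla_x\varphi$ is a unit vector, equal to $-(\cos y,\sin y)$ at $x_0$, so
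$\abs{\pa_y\nabla_x\varphi}\geq1/2$ if the disc is small. Multiplying and normalising, we write
$\chi u_1u_2$, up to $O(\lambda^{-1})$ in $L^2$, as a superposition with bounded mass of functions of
the form \eqref{eq:model}.

Now cut $a$ into a bounded number of pieces with small support. We have
\begin{equation}
\abs{\nabla_x\Theta}^2=\kappa_1^2+\kappa_2^2+2\kappa_1\kappa_2\la e_1,e_2\ra\,\, ,
\end{equation}
and by \eqref{eq:admissible} the numbers $(\kappa_1\pm\kappa_2)^2$ stay away from $1$. So on a
neighbourhood of each piece either $\abs{e_1\wedge e_2}\geq c$ or
$\big\lvert\abs{\nabla_x\Theta}^2-1\big\rvert\geq c$. In the first case $\Theta_{xy}$ is invertible
and, the piece being small, almost constant. This gives \eqref{eq:injective}, and the piece is a
transversal product.

In the second case let $L=-\lambda^{-2}\Delta-1$ and $a'=a/(\abs{\nabla_x\Theta}^2-1)$. Then
$L(\ue^{\ui\lambda\Theta}a')=\ue^{\ui\lambda\Theta}(a+\lambda^{-1}a'')$, where $a''$ is bounded in
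$C^\infty$ and supported in $\supp a$. Since $L$ has norm at most $3/\lambda$ on $\cE_\lambda$,
\begin{equation}
\norm{\Pi_\lambda(\ue^{\ui\lambda\Theta}a)}\leq3\lambda^{-1}\norm{\Pi_\lambda(\ue^{\ui\lambda\Theta}a')}
+\lambda^{-1}\norm{\Pi_\lambda(\ue^{\ui\lambda\Theta}a'')}
\end{equation}
for each $y$. Applying this twice we get $O(\lambda^{-2})$, so the piece contributes
$O(\lambda^{-1})$.
\end{proof}

\section{Proofs of Theorems \ref{thm:negative} and \ref{thm:local}}\label{sec:proofs}

Let $v$ be a transversal product. Its autocorrelation function is
\begin{equation}
C[v](t):=\la\ue^{\ui t(\lambda-P)}v,v\ra\,\, ,
\end{equation}
and it is bounded by \eqref{eq:bilinear}. Both theorems will follow from the next estimate.

\begin{prop}\label{prop:correlation}
Let $\beta$ range over a bounded subset of $C_c^\infty([1,4])$. There is a $\tau_1\in(0,r_0]$ such that
\begin{equation}\label{eq:short}
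\biggabs{\int\beta(t/\tau)\,C[v](t)\,\ud t}\leq C(\lambda\tau)^{-1/2}
\qquad\text{for}\quad\lambda^{-1/3}\leq\tau\leq\tau_1\,\, .
\end{equation}
If $K<0$ on $M$, there is in addition a $C_0\geq1$ such that
\begin{equation}\label{eq:long}
\biggabs{\int\beta(t/\tau)\,C[v](t)\,\ud t}\leq C\ue^{C_0\tau}\lambda^{-1/2}
\qquad\text{for}\quad\tau_1\leq\tau\leq\ln\lambda\,\, .
\end{equation}
\end{prop}

The integral to be estimated is $\iint W_\tau(x,x')v(x')\overline{v(x)}\,\ud x\ud x'$. When we insert
Proposition \ref{prop:kernel} and \eqref{eq:model}, we meet the phase
\begin{equation}\label{eq:Psi}
\Psi=d(x,x')+\Theta(x',y')-\Theta(x,y)\,\, ,\qquad(x,y),(x',y')\in V\,\, ,
\end{equation}
where in the case of \eqref{eq:kernel-long} $d(x,x')$ stands for $d(x,gx')$. We group the variables
according to the eigenfunction they come from,
\begin{equation}
X=(y_1,y_1')\,\, ,\qquad Y=(y_2,y_2')\,\, ,\qquad\theta=(x,x')\,\, ,
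\end{equation}
and set $F(X)=\overline{f_1(y_1)}f_1(y_1')$ and $G(Y)=\overline{f_2(y_2)}f_2(y_2')$. Both functions have
norm one. Let $\gamma:[0,\ell]\to M$ be the unit speed geodesic from $x$ to $x'$ whose length is
$\ell=d(x,x')>0$. Let $J_0,J_1$ be the solutions of $J''+K(\gamma)J=0$ with
\begin{equation}
J_0(0)=0\, ,\quad J_0'(0)=1\, ,\qquad J_1(0)=1\, ,\quad J_1'(0)=0\,\, .
\end{equation}
In both cases of Proposition \ref{prop:kernel} there are no conjugate points, so $J_0(\ell)>0$.

\begin{lem}\label{lem:det}
We have $\abs{\det E_\Psi}\geq c$, and at every point where $\Psi_\theta=0$
\begin{equation}\label{eq:det}
\abs{\det D_\Psi}\geq c\,\frac{\abs{J_1'(\ell)}}{J_0(\ell)}\,\, .
\end{equation}
\end{lem}

\begin{proof}
The first claim is clear, since $\det E_\Psi=\pm\det\Theta_{xy}(x,y)\det\Theta_{xy}(x',y')$.

At a critical point $\Psi_{\theta\theta}$ is the covariant Hessian. We may express $D_\Psi$ in
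orthonormal frames of $T_xM\oplus T_{x'}M$, which changes the determinant by a factor bounded above
and below. Write $e_j'$ for $e_j$ evaluated at $(x',y_j')$. For the $\theta$-columns we use the frame
$e_1^\perp,e_1'^\perp,e_1,e_1'$, and for the $\theta$-rows the frame
$e_2^\perp,e_2'^\perp,e_2,e_2'$.

We have $\Psi_{XY}=0$. Because $\pa_{y_1}e_1$ is orthogonal to $e_1$, the rows $y_1$ and $y_1'$ each
contain a single non-zero entry, in the columns $e_1^\perp$ and $e_1'^\perp$ respectively. In the same
way the columns $y_2$ and $y_2'$ each contain a single non-zero entry, in the rows $e_2^\perp$ and
$e_2'^\perp$. By \eqref{eq:transversal} these four entries are bounded below in modulus. Expanding
along them gives $\abs{\det D_\Psi}\geq c\abs{\det H}$, where $H$ is the $2\times2$ block of the
Hessian with rows $e_2,e_2'$ and columns $e_1,e_1'$.

Differentiating $\abs{\nabla_x\varphi_j}^2=1$ gives $\nabla_x^2\varphi_j(e_j,\cdot)=0$. Therefore
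$\nabla_x^2\Theta(e_2,e_1)=0$, and likewise at $x'$, so only the distance function contributes to $H$.
Let $n$ be a parallel unit normal along $\gamma$, and consider a vector in $T_xM\oplus T_{x'}M$ with
normal components $p$ and $q$. By the second variation formula the Hessian of $d$ on this vector is
$J(\ell)J'(\ell)-J(0)J'(0)$, where $J$ solves the Jacobi equation with $J(0)=p$ and $J(\ell)=q$. Using
the Wronskian identity $J_1J_0'-J_1'J_0=1$ we find that this is
\begin{equation}
\frac{J_1(\ell)\,p^2-2pq+J_0'(\ell)\,q^2}{J_0(\ell)}\,\, .
\end{equation}
The determinant of this quadratic form is $(J_1J_0'-1)/J_0^2=J_1'/J_0$, evaluated at $\ell$. Hence
\begin{equation}
\det H=\la e_1,n\ra\la e_2,n\ra\la e_1',n\ra\la e_2',n\ra\,\frac{J_1'(\ell)}{J_0(\ell)}\,\, .
\end{equation}
Finally, $\Psi_\theta=0$ means that $\kappa_1e_1+\kappa_2e_2=-\dot\gamma(0)$ and
$\kappa_1e_1'+\kappa_2e_2'=-\dot\gamma(\ell)$. Thus
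$\abs{\la e_1,n\ra}=\kappa_2\abs{e_1\wedge e_2}\geq c$, and the other three factors are bounded below
in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correlation}]
By \eqref{eq:bilinear} the error terms in \eqref{eq:kernel-short} and \eqref{eq:kernel-long} are
acceptable, and we only have to consider the main terms.

We start with \eqref{eq:short}. As $\ell\to0$ we have $J_1'(\ell)/J_0(\ell)=-K(x)+O(\ell)$. By
\eqref{eq:injective} we can therefore choose $\tau_1$ so that the right hand side of \eqref{eq:det} is
bounded below for $\ell\leq5\tau_1$. In local coordinates we substitute
\begin{equation}
x'=x+\tau w\,\, ,\qquad y'=y+\tau z\,\, ,
\end{equation}
and set $\Phi=\Psi/\tau$ and $\mu=\lambda\tau\geq\lambda^{2/3}$. The main term becomes
\begin{equation}\label{eq:rescaled}
(\lambda/\tau)^{1/2}\lambda^2\tau^4\int\ue^{\ui\mu\Phi}A\,
F(y_1,y_1+\tau z_1)\,G(y_2,y_2+\tau z_2)\,\ud x\,\ud w\,\ud y\,\ud z\,\, ,
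\end{equation}
where the amplitude $A$ is bounded in $C^\infty$, and $\abs{w}$ is comparable to $1$ on its support.
We split the phase as
\begin{equation}\label{eq:split}
\Phi=\frac{d(x,x+\tau w)+\Theta(x+\tau w,y+\tau z)-\Theta(x,y+\tau z)}{\tau}
+\frac{\Theta(x,y+\tau z)-\Theta(x,y)}{\tau}\,\, .
\end{equation}
The first term is bounded in $C^\infty$. The $x$-derivatives of the second term are $O(\abs{z})$, and
by \eqref{eq:injective} its $x$-gradient has length at least $c\abs{z}$. So if $\abs{z}$ exceeds a
suitable constant, integration by parts in $x$ gains any power of $\mu$. This part of
\eqref{eq:rescaled} is $O(\lambda^{-\infty})$, and we may insert a smooth cutoff which keeps $z$
bounded.

Then \eqref{eq:split} shows that $(\Phi,A)$ is $B$-bounded with $B$ independent of $\lambda$ and
$\tau$. The substitution is linear and acts separately on the groups $X$, $Y$ and $\theta$, with
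determinants $\tau$, $\tau$ and $\tau^2$. Consequently
\begin{equation}
\det E_\Phi=\tau^{-4}\tau^2\tau^2\det E_\Psi=\det E_\Psi\,\, ,\qquad
\det D_\Phi=\tau^{-6}\tau^3\tau^3\det D_\Psi=\det D_\Psi\,\, ,
\end{equation}
and by Lemma \ref{lem:det} the hypotheses of Corollary \ref{cor:hormander} hold uniformly. In the new
variables $F$ and $G$ have norm $\tau^{-1/2}$. So \eqref{eq:rescaled} is bounded by a constant times
\begin{equation}
(\lambda/\tau)^{1/2}\lambda^2\tau^4\,(\lambda\tau)^{-3}\,\tau^{-1}=(\lambda\tau)^{-1/2}\,\, .
\end{equation}

For \eqref{eq:long} let $-k_1^2\leq K\leq-k_0^2<0$. Then $J_1\geq1$, so $J_1'(\ell)\geq k_0^2\ell$,
while $J_0(\ell)\leq\ell\,\ue^{k_1\ell}$. The right hand side of \eqref{eq:det} is thus at least
$c\,\ue^{-k_1\ell}$. For each term of \eqref{eq:kernel-long} we apply Corollary \ref{cor:hormander}
directly to $\Psi$, with $\mu=\lambda$ and $B=C\ue^{C\tau}$, and obtain the bound
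$B^C\lambda^{1/2}\lambda^2\lambda^{-3}$. Summing over the $O(\ue^{C\tau})$ terms gives
\eqref{eq:long}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Choose an even Schwartz function $\rho(s)=\int\hat\rho(t)\ue^{\ui ts}\,\ud t$ with $\rho\geq0$ on $\R$,
$\rho\geq1$ on $[-1,1]$ and $\supp\hat\rho\subset[-1,1]$. For a transversal product $v$ and $T>0$,
positivity gives
\begin{equation}\label{eq:positivity}
\sum_{\abs{\mu_n-\lambda}\leq1/T}\abs{\la v,\psi_n\ra}^2
\leq\sum_n\rho\big(T(\lambda-\mu_n)\big)\abs{\la v,\psi_n\ra}^2
=\frac1T\int\hat\rho\bigg(\frac tT\bigg)C[v](t)\,\ud t\,\, .
\end{equation}
Let $\omega\in C_c^\infty([-2,2])$ be even, with $0\leq\omega\leq1$ and $\omega=1$ on $[-1,1]$. Put
$\tau_0=\lambda^{-1/3}$ and insert the partition of unity
\begin{equation}
1=\omega(t/\tau_0)+\sum_{\tau=2^j\tau_0,\,j\geq0}\big(\omega(t/2\tau)-\omega(t/\tau)\big)
\end{equation}
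into the last integral. Since $C[v]$ is bounded, the first term contributes $O(\tau_0)$. In the sum
only $\tau\leq T$ occur. As $C[v](-t)=\overline{C[v](t)}$, each of these terms is twice the real part of
an integral as in Proposition \ref{prop:correlation}, with $\beta$ in a bounded set. The terms with
$\tau\leq\tau_1$ add up to $O((\lambda\tau_0)^{-1/2})=O(\lambda^{-1/3})$. So for
$\tau_1\leq T\leq\ln\lambda$
\begin{equation}\label{eq:window}
\sum_{\abs{\mu_n-\lambda}\leq1/T}\abs{\la v,\psi_n\ra}^2
\leq\frac CT\Big(\lambda^{-1/3}+\ue^{C_0T}\lambda^{-1/2}\Big)\,\, .
\end{equation}
With $T=(\ln\lambda)/(6C_0)$ the right hand side is $O(\lambda^{-1/3}/\ln\lambda)$. Now
$\overline{u_3}$ is a normalised eigenfunction of frequency $\lambda$, hence
$\abs{\la v,\overline{u_3}\ra}\leq C\lambda^{-1/6}(\ln\lambda)^{-1/2}$. The integral in
\eqref{eq:negative} is $\la\Pi_\lambda(\chi u_1u_2),\overline{u_3}\ra$, and Lemma \ref{lem:reduction}
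finishes the proof.
\end{proof}

For the second theorem we stop at a fixed small time.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $T=\tau_1\leq1$ in \eqref{eq:positivity}. Then only \eqref{eq:short} is needed, and the preceding
argument gives $\norm{\Pi_\lambda v}\leq C\lambda^{-1/6}$. By Lemma \ref{lem:reduction}
\begin{equation}\label{eq:cluster}
\biggabs{\int_M\chi\,u_1u_2u_3\,\ud x}\leq C\lambda^{-1/6}\norm{u_1}\norm{u_2}\norm{u_3}
\qquad\text{for}\quad u_j\in\cE_{\lambda_j}\,\, .
\end{equation}

Now let $\norm{u_j}_{\lambda_j}=1$, and let $u_j^m$, $m\in\Z$, be the spectral projection of $u_j$ to
$[\lambda_j+m,\lambda_j+m+1)$. Since $\abs{\mu_n^2-\lambda_j^2}\geq\lambda_j\abs{\mu_n-\lambda_j}$, we
have $\sum_m(1+m^2)\norm{u_j^m}^2\leq C$, and hence $\sum_m\norm{u_j^m}\leq C$. Write
$u_j=u_j'+u_j''$, where $u_j'$ is the sum over $\abs{m}\leq\delta\lambda/10$. The shifted frequencies
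which occur in the $u_j'$ are $\delta/2$-admissible, so \eqref{eq:cluster} gives
$\int\chi u_1'u_2'u_3'\,\ud x=O(\lambda^{-1/6})$.

On the spectral support of $u_j''$ we have $\abs{\mu_n^2-\lambda_j^2}\geq c(\mu_n^2+\lambda^2)$. Thus
$\norm{u_j''}\leq C\lambda^{-1}$ and $\norm{u_j''}_{H^2}\leq C\lambda$, and Agmon's inequality
$\norm{u}_{L^\infty}^2\leq C\norm{u}\norm{u}_{H^2}$ shows that $u_j''$ is bounded. Moreover
$\norm{u_j'}_{L^\infty}\leq C\lambda^{1/2}$, by \eqref{eq:kernel-short} with $\tau=r_0$ as in the proof
of Lemma \ref{lem:reduction}. So each term which contains a factor $u_j''$ is $O(\lambda^{-1/2})$, and
\eqref{eq:local} follows.

To see that the estimate is sharp, pick $x_0$ with $\chi(x_0)\neq0$. By \eqref{eq:admissible} there are
unit vectors $\xi_j\in T_{x_0}M$ with $\sum_j\lambda_j\xi_j=0$, and they are uniformly transversal to
each other. Let $(s_j,y_j)$ be Fermi coordinates centred at $x_0$, where $s_j$ is the signed distance
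from the geodesic through $x_0$ orthogonal to $\xi_j$. Then $\abs{\nabla s_j}=1$ and
$\la\nabla s_j,\nabla y_j\ra=0$, and at $x_0$ we have $\nabla s_j=\xi_j$ and $\nabla^2s_j=0$. For a
small fixed $\varepsilon>0$ set
\begin{equation}
u_j=\lambda^{1/6}\,\omega(s_j/\varepsilon)\,\omega(\lambda^{1/3}y_j/\varepsilon)\,
\ue^{\ui\lambda_js_j}\,\, .
\end{equation}
Differentiating, one finds $\norm{u_j}_{\lambda_j}\leq C_\varepsilon$. The product $u_1u_2u_3$ is
supported within distance $C\varepsilon\lambda^{-1/3}$ of $x_0$. There the phase
$\sum_j\lambda_js_j$ is $O(\varepsilon^3)$, because it vanishes to third order at $x_0$. Hence the
integral has modulus at least $c\,\varepsilon^2\lambda^{1/2}\lambda^{-2/3}
=c\,\varepsilon^2\lambda^{-1/6}$.
\end{proof}

\section{Maass forms}\label{sec:maass}

Theorem \ref{thm:local} is local, so it can be used on non-compact surfaces too. Let $\HH$ be the
hyperbolic plane, with area element $\ud\mu=y^{-2}\ud x\ud y$. Fix a closed hyperbolic surface and a
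radius $r\leq1/2$ below its injectivity radius. Every disc $B(z,r)\subset\HH$ is then isometric to a
fixed disc in this surface. If $(\Delta+\lambda_j^2)u_j=0$ on $B(z,r)$ and $\zeta$ is a fixed radial
cutoff supported in the disc, Caccioppoli's inequality gives
$\norm{\zeta u_j}_{\lambda_j}\leq C\norm{u_j}_{L^2(B(z,r))}$. Hence for $\delta$-admissible frequencies
and smooth $\chi$ supported in $B(z,r/2)$
\begin{equation}\label{eq:disc}
\biggabs{\int_\HH\chi\,u_1u_2u_3\,\ud\mu}\leq C\lambda^{-1/6}\prod_{j=1}^3\norm{u_j}_{L^2(B(z,r))}\,\, ,
\end{equation}
and the constant does not change when $z$ and $\chi$ are moved by an isometry. In particular, for the
$L^2$-normalised eigenfunctions of any hyperbolic surface the third moment against a smooth compactly
supported function is $O(\lambda^{-1/6})$. This is the improvement of \cite{Hua24} mentioned in the
introduction.

From now on we consider $SL_2(\Z)\backslash\HH$, with its standard fundamental domain $\cF$. Let $u$ be
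an even normalised Hecke--Maass cusp form with eigenvalue $1/4+t^2$, $t>0$, and Hecke eigenvalues $a(n)$. It
has the expansion
\begin{equation}
u(x+\ui y)=\varrho\sum_{n\neq0}a(\abs{n})\sqrt{y}\,K_{\ui t}(2\pi\abs{n}y)\,\ue^{2\pi\ui nx}\,\, .
\end{equation}
We use the following estimates, valid for every $\varepsilon>0$ and $X>0$:
\begin{equation}\label{eq:hecke}
\sum_{n\leq X}\abs{a(n)}^2\leq C_\varepsilon t^\varepsilon X\,\, ,\qquad
L(1,\mathrm{sym}^2u)\leq C_\varepsilon t^\varepsilon\,\, ,\qquad
\abs{\varrho}^2\leq C_\varepsilon t^\varepsilon\cosh\pi t\,\, .
\end{equation}
The first two are due to Iwaniec, see \cite[Chapter 8]{Iwa02}, and the third to Hoffstein and Lockhart
\cite{HofLoc94}. They allow us to control the cusp.

\begin{lem}\label{lem:cusp}
The function $N_u(z):=\norm{u}_{L^2(B(z,r))}$ satisfies $N_u(z)\leq C_\varepsilon t^\varepsilon$ on
$\cF$, and $\int_\cF N_u^2\,\ud\mu\leq C$.
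\end{lem}

\begin{proof}
By unfolding, the integral is the area of a disc of radius $r$. For the pointwise bound we use Parseval's
identity, \eqref{eq:hecke} and the formula $\int_0^\infty K_{\ui t}(s)^2\,\ud s=\pi^2/(4\cosh\pi t)$.
They give
\begin{equation}
\int_Y^\infty\!\!\int_0^1\abs{u}^2\,\frac{\ud x\ud y}{y^2}
=2\abs{\varrho}^2\int_0^\infty K_{\ui t}(2\pi s)^2\sum_{n\leq s/Y}\abs{a(n)}^2\,\frac{\ud s}{s}
\leq C_\varepsilon\frac{t^{2\varepsilon}}{Y}\,\, .
\end{equation}
For $z=x+\ui y\in\cF$ the disc $B(z,r)$ is covered by $O(y)$ integer translates of the strip
$[0,1]\times[y/2,\infty)$, and the claim follows.
\end{proof}

Let $u_1,u_2,u_3$ be three such forms, with $\delta$-admissible spectral parameters $t_1,t_2,t_3$, and
write $t=t_3$. The triple product $L$-function $L(s,u_1\times u_2\times u_3)$ has degree eight and
analytic conductor of size $t^8$, so the convexity bound at the central point is $t^{2+\varepsilon}$.

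\begin{thm}\label{thm:L}
Let $u_1,u_2,u_3$ be even Hecke--Maass cusp forms for $SL_2(\Z)$ whose spectral parameters are
$\delta$-admissible. Then for every $\varepsilon>0$
\begin{equation}
\big\lvert L\big(\tfrac12,u_1\times u_2\times u_3\big)\big\rvert
\leq C_{\delta,\varepsilon}\,t^{5/3+\varepsilon}\,\, .
\end{equation}
\end{thm}

When two of the forms are fixed the conductor has the same size, and the exponent $5/3$ is the one
obtained by Bernstein and Reznikov \cite{BerRez10}. It was lowered to $4/3$ in that situation by
Blomer, Jana and Nelson \cite{BloJanNel23}. We know of no earlier subconvex bound in the spectral
aspect for three unrelated forms whose parameters grow together.

\begin{proof}
We can assume that $t$ is large, so that the frequencies $(1/4+t_j^2)^{1/2}$ are
$\delta/2$-admissible. Let $\chi_z$ be the translate to $z$ of a fixed smooth radial function with
integral one, supported in a disc of radius $r/2$. By unfolding,
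\begin{equation}
I:=\int_\cF u_1u_2u_3\,\ud\mu=\int_\cF\bigg(\int_\HH\chi_z\,u_1u_2u_3\,\ud\mu\bigg)\ud\mu(z)\,\, .
\end{equation}
From \eqref{eq:disc}, Lemma \ref{lem:cusp} and the Cauchy--Schwarz inequality we obtain
\begin{equation}\label{eq:period}
\abs{I}\leq Ct^{-1/6}\int_\cF N_{u_1}N_{u_2}N_{u_3}\,\ud\mu\leq C_\varepsilon t^{-1/6+\varepsilon}\,\, .
\end{equation}
Watson's formula \cite{Wat02} states that, with an absolute constant $c_0>0$,
\begin{equation}
\abs{I}^2=c_0\,
\frac{\prod_{\pm,\pm}\big\lvert\Gamma\big(\frac14+\frac{\ui}{2}(t_1\pm t_2\pm t_3)\big)\big\rvert^2}
{\prod_{j=1}^3\big\lvert\Gamma\big(\frac12+\ui t_j\big)\big\rvert^2}\,\,
\frac{L\big(\frac12,u_1\times u_2\times u_3\big)}{\prod_{j=1}^3L(1,\mathrm{sym}^2u_j)}\,\, .
\end{equation}
By \eqref{eq:admissible} the four numbers $\abs{t_1\pm t_2\pm t_3}$ are comparable to $t$, and their sum
is $2(t_1+t_2+t_3)$. So the exponentials in Stirling's formula cancel, and the quotient of gamma factors
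is comparable to $t^{-2}$. Together with \eqref{eq:hecke} and \eqref{eq:period} this bounds the central
value by $C_\varepsilon t^{2-1/3+5\varepsilon}$, which proves the theorem.
\end{proof}

\end{document}
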